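\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathcal A}
\newcommand{\HH}{\mathcal H}
\newcommand{\DD}{\mathcal D}
\newcommand{\Ai}{\mathrm{Ai}}
\newcommand{\ii}{\mathbf i}
\newcommand{\1}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\renewcommand{\d}{\mathrm d}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[A linear equation for the Airy$_\beta$ line ensemble]{A linear equation for all finite-dimensional distributions of the Airy$_\beta$ line ensemble}
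\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $\beta>0$ and every number $m$ of times, we show that the joint distributions of the Airy$_\beta$ line ensemble are boundary values of solutions of one explicit linear second order equation with $2^m-1$ auxiliary variables. In the complex domain the equation has a unique normalized solution, and these solutions determine the whole line ensemble. The temperature enters through a single coefficient. As a consequence, the expansion of the multi-time Laplace transforms around $\beta=\infty$ has nonnegative terms and converges for all $\beta>0$. All three results come from a finite linear system for the Dyson Brownian Motion with finitely many particles.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivations}
Fix $\beta>0$ and set $\alpha=2/\beta$, $L=N^{1/3}$. Seen from its right edge, the stationary Dyson Brownian Motion $\lambda_1(t)\ge\dots\ge\lambda_N(t)$ solves
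\begin{equation}\label{eq_DBM}
 \d\lambda_i=\frac{2}{\sqrt\beta}\,\d W_i+\sum_{i'\ne i}\frac{2\,\d t}{\lambda_i-\lambda_{i'}}-\frac{\lambda_i+2L^2}{L}\,\d t .
\end{equation}
As $N\to\infty$, it converges in law to the \emph{Airy$_\beta$ line ensemble} $\A_1(t)\ge\A_2(t)\ge\dots$, see \cite{La,GXZ} and \cite[Theorem 1.2]{HZ}.\footnote{We use the time scale of \cite{GK}. Our time $t$ is the time $2t$ of \cite{GXZ,HZ}.} The same object is the edge limit of $\beta$-corners processes and of many other particle systems \cite{GXZ,HZ,HXX}.

Two values of $\beta$ are exactly solvable. At $\beta=2$ the line ensemble is determinantal \cite{PS}. At $\beta=\infty$ Gorin and Kleptsyn \cite{GK} described its fluctuations through a random walk on the zeros $\mathfrak a_1>\mathfrak a_2>\dots$ of the Airy function, with jump rates $2/(\mathfrak a_i-\mathfrak a_j)^2$. For the remaining values of $\beta$, tridiagonal matrices reduce the law of $\A_k(t)$ at a single time to a one-dimensional diffusion \cite{RRV}, or to a linear equation in two variables \cite{BV}. This reduction does not respect the dynamics, and \cite{GK} singled out the multi-time distributions at general $\beta$ as a major open problem.

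We show that a reduction to finitely many variables exists for any number of times. It is found by letting the random walk of \cite{GK} run at finite $\beta$, with one walker on each eigenvalue.

\subsection{The equation and its solutions}
Fix $t_1\le\dots\le t_m$ and write $[m]=\{1,\dots,m\}$. Take variables $x_1,\dots,x_m$, and one variable $y_S$ for each nonempty $S\subset[m]$. We abbreviate $\partial_S=\partial/\partial y_S$, $y_j=y_{\{j\}}$ and $Y=y_1+\dots+y_m$. Let $S_-$ and $S_+$ be the smallest and the largest elements of $S$, and let $S_{\le l}=S\cap[1,l]$, $S_{\ge l}=S\cap[l,m]$. Define
\begin{multline}\label{eq_H}
 \HH_x=\sum_S y_S\sum_{l\in S}\partial_{S_{\le l}}\partial_{S_{\ge l}}
 +2\sum_{A,B:\,A_+<B_-}(t_{B_-}-t_{A_+})\,y_Ay_B\,\partial_{A\cup B}\\
 -\sum_S(t_{S_+}-t_{S_-})\,y_S\partial_S+\sum_{|S|=2}y_S-Y^2-\sum_{j=1}^m x_jy_j .
\end{multline}
This operator does not depend on $\beta$. Our equation is
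\begin{equation}\label{eq_main}
 \frac2\beta\left(\frac{\partial}{\partial x_1}+\dots+\frac{\partial}{\partial x_m}\right)G=\HH_x\,G .
\end{equation}
Probabilistic information is read off at $y=0$ by the functional
$$
 \DD G=\frac{\partial^m}{\partial z_1\cdots\partial z_m}\,G\bigl(y(z)\bigr)\Big|_{z=0},\qquad y(z)_S=\prod_{j\in S}z_j .
$$

\begin{theorem}\label{Theorem_distributions}
Let $\beta>0$, $t_1<\dots<t_m$ and $k_1,\dots,k_m\ge1$. There are complex Radon measures $J(\d x;y)$ on $\R^m$, entire in $y\in\C^{2^m-1}$, which solve \eqref{eq_main} in the sense of distributions and satisfy
$$
 \DD J(\d x)=\P\bigl(\A_{k_1}(t_1)\in\d x_1,\ \dots,\ \A_{k_m}(t_m)\in\d x_m\bigr).
$$
They also have the following properties.
\begin{enumerate}
 \item $J=0$ if, for some $j$, we have $y_S=0$ for all $S\ni j$.
 \item If all $y_j\ge0$ and $|y_S|\le\prod_{j\in S}y_j$, then the total variation of $J$ on a compact set $K$ is at most $C_K\exp\bigl(-c\sum_j y_j^{3/2}\bigr)$, with $c>0$.
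 \item If $k_1=\dots=k_m=1$ and all $y_S\ge0$, then $J\ge0$.
\end{enumerate}
\end{theorem}

The next result shows that the equation loses no information. Let $\1=(1,\dots,1)$, $\|y\|=\max_S|y_S|^{1/|S|}$, and $\Gamma=\{u\in\C:\ 0.29\pi\le\arg u\le0.99\pi\}$.

\begin{theorem}\label{Theorem_uniqueness}
Let $\beta>0$ and $t_1\le\dots\le t_m$. On the domain $\Im x_1,\dots,\Im x_m>0$, $y\in\C^{2^m-1}$, the equation \eqref{eq_main} has exactly one holomorphic solution such that $G(x;0)=1$ and, for each $x$ and some $C=C(x)$,
\begin{equation}\label{eq_class}
 \bigl|e^{\sqrt u\,Y}G(x+u\1;y)\bigr|\le C\exp\bigl(C\|y\|^2|u|^{-1/2}\bigr),\qquad u\in\Gamma,\quad|u|\ge\max(C,\|y\|).
\end{equation}
This solution satisfies
\begin{equation}\label{eq_resolvents}
 (-1)^m\frac{\partial^m}{\partial x_1\cdots\partial x_m}\DD G=\E\prod_{j=1}^m\sum_{i\ge1}\frac1{(x_j-\A_i(t_j))^2}.
\end{equation}
The functions \eqref{eq_resolvents}, for all $m$ and all times, determine the law of $\A$.
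\end{theorem}

One motivation of \cite{GK} was the numerical accuracy of expansions around $\beta=\infty$, even at $\beta=1$. For the Laplace transforms we obtain an exact statement.

\begin{theorem}\label{Theorem_temperature}
Let $t_1\le\dots\le t_m$ and $T_1,\dots,T_m>0$. There is a positive measure $Q$ on $[0,\infty)$, independent of $\beta$ and of total mass $\prod_j\sum_ie^{T_j\mathfrak a_i}$, such that
\begin{equation}\label{eq_Laplace}
 \E\prod_{j=1}^m\sum_{i\ge1}e^{T_j\A_i(t_j)}=\int_0^\infty e^{2a/\beta}\,Q(\d a)\qquad\text{for all }\beta>0.
\end{equation}
In particular, the left-hand side is a power series in $1/\beta$ with nonnegative coefficients and infinite radius of convergence.
\end{theorem}

Behind these theorems is an exact result for \eqref{eq_DBM}, Theorem \ref{Theorem_finite}. Each multi-time distribution function is a component of a solution of a finite first order linear system, with coefficients affine in $x$. For the largest eigenvalue we identify this solution uniquely and express it through sums over paths with positive weights.

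\begin{example}
Let $m=2$ and $\tau=t_2-t_1$. Then
$$
 \HH_x=y_1\partial_1^2+y_2\partial_2^2+y_{12}(\partial_1+\partial_2)\partial_{12}+\tau(2y_1y_2-y_{12})\partial_{12}+y_{12}-Y^2-x_1y_1-x_2y_2 .
$$
At $\beta=\infty$ the equation becomes $\HH_xG=0$. Put $z_j=x_j+y_j$, $e=y_{12}-y_1y_2$, and look for $G=\Ai(z_1)\Ai(z_2)+eK(z_1,z_2)+O(e^2)$. At $e=0$ we get $(\tau-\partial_{z_1}-\partial_{z_2})K=\Ai(z_1)\Ai(z_2)$. The decaying solution is
$$
 K(z_1,z_2)=\int_0^\infty\Ai(z_1+r)\Ai(z_2+r)\exp(-\tau r)\,\d r,
$$
and $K(\mathfrak a_i,\mathfrak a_j)/(\Ai'(\mathfrak a_i)\Ai'(\mathfrak a_j))$ is the transition probability of the walk in \cite{GK}.
\end{example}

\subsection{Comparison to previous results}
At $\beta=2$, nonlinear differential equations for multi-time distributions were found by Tracy and Widom \cite{TW} and by Adler and van Moerbeke \cite{AvM}. Both derivations use structures special to $\beta=2$. We know of no earlier closed equation for the distributions at an arbitrary number of times at any finite $\beta\ne2$. This includes real symmetric matrices, for which the once conjectured determinantal answer was refuted numerically in \cite{BFP}.

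Two descriptions of $\A$ were available at general $\beta$. Gorin, Xu and Zhang \cite{GXZ} expanded the left-hand side of \eqref{eq_Laplace} in an infinite series of Brownian integrals, analytic in $\beta$; see \cite{So} for $\beta=1,2$. They also proved that these moments are finite and determine $\A$ \cite[Theorem 1.4]{GXZ}, which we use. Huang and Zhang \cite{HZ} characterized $\A$ by a stochastic equation in a space of meromorphic functions. Neither description is finite-dimensional. For equal times, Theorem \ref{Theorem_temperature} follows from the Feynman--Kac formula of \cite{GS}.

For $m=1$ our finite system is the Gaussian version of a known system for Selberg integrals, see Forrester and Rains \cite{FR}. Also for $m=1$, a formal Laplace transform in $y$ and a rescaling turn \eqref{eq_main} into the equation of Bloemendal and Vir\'ag \cite{BV} with parameter $4/\beta$. Linear equations for averages of characteristic polynomials at one time appear in \cite{DL}. Bourgade and Huang \cite{BH} used such equations to characterize the Airy$_\beta$ point process for rational $\beta$, and Theorem \ref{Theorem_uniqueness} is close in spirit to their result. Loop equations for two coupled matrices at general $\beta$ were derived in \cite{BEMP}. The quantum isomonodromy systems of \cite{Re} suggested to us that a closed system might exist; they are not used in the proofs.

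\subsection{What remains open}
The measures $J$ in Theorem \ref{Theorem_distributions} are constructed as subsequential limits. We expect that for the top line the properties (1)--(3) determine $J$ up to normalization on each line $x+\R\1$, but we do not prove this. Uniqueness is proved for the top particle at finite $N$, and at $N=\infty$ for the holomorphic solution of Theorem \ref{Theorem_uniqueness}.

\subsection{Our methods}
We attach labels to the eigenvalues and let two labels exchange places at rate $2/(\lambda_i-\lambda_{i'})^2$. The result is a Dunkl process. Dunkl operators were brought to the edge problem in \cite{GXZ}, where they extract high moments. We use them for a multi-time Gaussian integration by parts.

We apply it to observables in which label $i$ contributes a simple pole at each time from a set $S_i\subset[m]$. Differentiation in $x$ creates double poles. They are removed by shifting each label in its own direction, chosen according to $S_i$, and the cost of this choice is again an observable with simple poles. The variable $y_S$ counts the labels with $S_i=S$, which is why the number of variables stays bounded as $N\to\infty$.

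\section{Dyson Brownian Motion with exchanging labels}

This section introduces the labelled process and the two tools we need: integration by parts and the local law. Constants $C,c>0$ may depend on $\beta$, $m$ and the times. They do not depend on $N$, except in Section \ref{Section_finite}, where $N$ is fixed.

\subsection{The Dunkl process}
Let $\sigma_{ii'}$ act on functions of $U\in\R^N$ by exchanging $U_i$ and $U_{i'}$. Set $v=\alpha L$, $\Delta(U)=\prod_{i<i'}|U_i-U_{i'}|$, and
$$
 D_i=\frac{\partial}{\partial U_i}+\frac\beta2\sum_{i'\ne i}\frac{1-\sigma_{ii'}}{U_i-U_{i'}},\qquad \mu(\d U)\propto\Delta(U)^\beta e^{-|U|^2/(2v)}\,\d U .
$$
We rely on the following facts from \cite{R1,R2,RV}.
\begin{itemize}
 \item The $D_i$ commute. On polynomials, the adjoint of $D_i$ in $L^2(\mu)$ is $D_i^*=U_i/v-D_i$.
 \item Let $q=e^{-t/L}$. The formula $(\mathcal P_tf)(U)=\bigl(\exp\bigl(\frac v2(1-q^2)\sum_iD_i^2\bigr)f\bigr)(qU)$ gives the action on polynomials of a Markov semigroup, reversible for $\mu$. Its transition density is a constant times
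 \begin{equation}\label{eq_Mehler}
  \Delta(U')^\beta\exp\Bigl(-\frac{q^2|U|^2+|U'|^2}{2v(1-q^2)}\Bigr)\,\mathsf E\Bigl(\frac{qU}{v(1-q^2)},U'\Bigr).
 \end{equation}
 \item The Dunkl kernel $\mathsf E$ is symmetric in its two arguments, and $\mathsf E(U,\cdot)$ is the Laplace transform of a probability measure on the convex hull of the permutations of $U$. Hence $\log\mathsf E$ is convex in each argument and $\mathsf E(U,U')\le e^{|U||U'|}$.
\end{itemize}
Let $U(t)$ be the stationary process and put $X_i(t)=U_i(t)-2L^2$. The decreasing rearrangement of $X(t)$ is the process \eqref{eq_DBM}, for all $\beta>0$ \cite{De}.

\begin{lemma}\label{Lemma_parts}
Let $f_1,\dots,f_m$ be $C^1$ functions on $\R^N$ which, with their gradients, grow at most exponentially. In all products, the $l$th factor is evaluated at $X(t_l)$. Put $f=f_1\cdots f_m$ and
$$
 D_i^lf=f_1\cdots\frac{\partial f_l}{\partial X_i}\cdots f_m+\frac\beta2\sum_{i'\ne i}(\sigma_{ii'}f_1)\cdots(\sigma_{ii'}f_{l-1})\,\frac{f_l-\sigma_{ii'}f_l}{X_i-X_{i'}}\,f_{l+1}\cdots f_m .
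$$
Then
$$
 \E\bigl[(X_i(t_j)+2L^2)f\bigr]=\alpha L\sum_{l=1}^me^{-|t_j-t_l|/L}\,\E\bigl[D_i^lf\bigr].
$$
\end{lemma}
\begin{proof}
First let the $f_l$ be polynomials, viewed as multiplication operators. Then
$$\E f=\langle1,f_1\mathcal P_{t_2-t_1}f_2\cdots\mathcal P_{t_m-t_{m-1}}f_m1\rangle_\mu .$$
Replace $f_j$ by $U_if_j=v(D_i+D_i^*)f_j$. Move $D_i$ to the right end and $D_i^*$ to the left end, where both give zero. Each passage through $\mathcal P_t$ produces a factor $q$, because $D_i\mathcal P_t=q\mathcal P_tD_i$ and $\mathcal P_tD_i^*=qD_i^*\mathcal P_t$. Each passage through $f_l$ produces the commutator
$$
 [D_i,f_l]=[f_l,D_i^*]=\frac{\partial f_l}{\partial U_i}+\frac\beta2\sum_{i'\ne i}\sigma_{ii'}\circ\frac{f_l-\sigma_{ii'}f_l}{U_i-U_{i'}} .
$$
Now move $\sigma_{ii'}$ to the left end. It commutes with $\mathcal P_t$, fixes $1$, and acts on $f_1,\dots,f_{l-1}$. This proves the identity for polynomials.

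Since $\mu$ has Gaussian tails, both sides are continuous in each $f_l$ for the norm $\sup e^{-\eps|U|^2}(|f_l|+|\nabla f_l|)$ with small $\eps$. We pass to imaginary exponentials by Taylor series, to $C_c^\infty$ by Fourier inversion, and to the general case by truncation and mollification.
\end{proof}

\subsection{Estimates at one time}
Let
$$
 P_j(z)=\prod_{i=1}^N(z-\lambda_i(t_j)),\qquad w_j(z)=\frac{P_j'(z)}{P_j(z)}-L .
$$
For $\Im z>0$ we have
\begin{equation}\label{eq_Ward}
 \sum_i|z-\lambda_i(t_j)|^{-2}=|\Im w_j(z)|/\Im z .
\end{equation}

\begin{lemma}\label{Lemma_local}
There is $c>0$ such that, for $z$ in any compact subset of $\{\Im z>0,\ \Re z\le\Im z\}$ and all $N$ large enough in terms of this subset,
$$
 \E\exp\bigl(c\,(\Im z)^2\,|w_j(z)+\sqrt z|^2\bigr)\le2 .
$$
\end{lemma}
\begin{proof}
Let $s_N$ be the Stieltjes transform of the Gaussian $\beta$-ensemble scaled to $[-2,2]$, and let $s$ be that of the semicircle law. By \cite[Theorem 1.1 and Remark 1.3]{BMP},
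$$\E|s_N(E+\ii\eta)-s(E+\ii\eta)|^p\le(Cp)^{p/2}(N\eta)^{-p}$$
for all $p\ge1$, all sufficiently small $\eta>0$ and $|E|\le2+\eta$. We have $w_j(z)=-Ls_N(2+z/L^2)-L$, and $-Ls(2+z/L^2)-L\to-\sqrt z$ locally uniformly.
\end{proof}

\begin{lemma}\label{Lemma_moments}
Let each $\varphi_j(\lambda)$ be either $e^{T\lambda}$ with $T>0$, or $(x-\lambda)^{-2}$ with $\Im x>0$. Then $\E\prod_j\sum_i\varphi_j(\lambda_i(t_j))\to\E\prod_j\sum_i\varphi_j(\A_i(t_j))$.
\end{lemma}
\begin{proof}
By \eqref{eq_Ward} and Lemma \ref{Lemma_local}, for $K\ge1$ the sum $\sum_i(K^2+\lambda_i^2)^{-1}$ has bounded moments, and its mean is $O(K^{-1/2})$ for large $N$. Thus the particles below $-K$ contribute little when $K$ is large, and the number of the other particles is tight. This gives joint convergence in law of the sums. It also gives uniform integrability for $(x-\lambda)^{-2}$.

For the exponentials, $\sum_ie^{T\lambda_i}\le C(1+e^{2T\lambda_1})\sum_i(1+\lambda_i^2)^{-1}$. The ordered particles have a log-concave density, so $\log\P(\lambda_1>x)$ is concave by Pr\'ekopa's theorem. Since $\A_1$ has all exponential moments, for every $B$ there is a fixed interval over which this function has average slope below $-B$ for all large $N$. By concavity the slope stays below $-B$ to the right of that interval. Hence all exponential moments of $\lambda_1$ are bounded in $N$.
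\end{proof}

\section{A closed system for finitely many particles}\label{Section_finite}

\subsection{Patterns}
A \emph{pattern} is a set of marks $\xi\subset[N]\times[m]$. Its rows are $S_i=\{j:(i,j)\in\xi\}$ and its columns are $M_j=\{i:(i,j)\in\xi\}$. We write $\xi\pm(i,j)$ for adding or erasing a mark. For $i\notin M_l$ and $i'\in M_l$, the pattern $\xi^{i,i',l}$ is obtained by adding the mark $(i,l)$ and exchanging the rows $i$ and $i'$ within the columns $1,\dots,l-1$.

Given $h\in\R^m$, choose for each $S\subset[m]$ numbers $c_j^S$, $j\in S$, so that
$$
 r_l^S:=h_l-\sum_{j\in S}c_j^S\,e^{-|t_l-t_j|/L}
$$
vanishes for all $l\in S$. For distinct times there is exactly one such choice. Two directions are explicit.

\smallskip
\noindent{\bf (a)} For $h=\1$ and distinct times,
$$c_j^S=\tfrac12\bigl(\tanh\tfrac{d_-}{2L}+\tanh\tfrac{d_+}{2L}\bigr)>0,$$
where $d_\pm\in(0,\infty]$ are the distances from $t_j$ to the neighboring times of $S$. If some times of $S$ coincide, we let them share their weight equally. The function $t\mapsto\sum_jc_j^Se^{-|t-t_j|/L}$ equals $1$ at the times of $S$, is convex between them, and decays outside. Therefore $r_l^S\ge0$.

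\smallskip
\noindent{\bf (b)} For $h_l=e^{-t_l/L}$ and $S\ne\varnothing$, take $c^S_{S_-}=h_{S_-}$ and all other $c_j^S=0$. Then $r_l^S=h_l\bigl(1-e^{-2(t_{S_-}-t_l)/L}\bigr)$ for $l<S_-$, and $r_l^S=0$ for $l\ge S_-$. Also $r_l^\varnothing=h_l$.

\begin{definition}
A family of functions $f(M)$, $M\subset[N]$, regular as in Lemma \ref{Lemma_parts}, is \emph{admissible with exponent $s$} if $\sigma_{ii'}f(M)=f(\sigma_{ii'}M)$ for all $M$ and, for distinct $i,i'\notin M$,
$$
 f(M\cup i)-f(M\cup i')=(X_i-X_{i'})f(M\cup\{i,i'\}),\qquad\frac{\partial f(M)}{\partial X_i}=-s\,f(M\cup i).
$$
The second condition is required for every $i\notin M$.
\end{definition}

\begin{proposition}\label{Proposition_master}
Take $m$ admissible families with exponent $s$. Put $f(\xi)=\prod_jf_j(M_j)$ and $I(\xi)=\E f(\xi)$, and let $\nabla^l$ apply $\sum_i\partial/\partial X_i$ to the $l$th factor. Then
\begin{multline}\label{eq_master}
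 \frac1L\sum_{(i,j)\in\xi}c_j^{S_i}\,\E\bigl[(X_i(t_j)+2L^2)f(\xi)\bigr]\\
 =\alpha\sum_lh_l\,\E\bigl[\nabla^lf(\xi)\bigr]+\sum_{(i,l)\notin\xi}r_l^{S_i}\Bigl[\alpha s\,I(\xi+(i,l))+\sum_{i'\in M_l}I(\xi^{i,i',l})\Bigr].
\end{multline}
\end{proposition}
\begin{proof}
By Lemma \ref{Lemma_parts}, the left-hand side equals $\alpha\sum_{i,l}(h_l-r_l^{S_i})\,\E[D_i^lf(\xi)]$. The exchange terms in $D_i^l$ are antisymmetric in $i,i'$, so $\sum_iD_i^l=\nabla^l$. This accounts for the terms with $h_l$.

If $r_l^{S_i}\ne0$, then $i\notin M_l$. The derivative in $D_i^lf(\xi)$ then gives $-sf(\xi+(i,l))$. The term indexed by $i'$ vanishes if $i'\notin M_l$. If $i'\in M_l$, the divided difference equals $-f_l(M_l\cup i)$, and the earlier factors have their rows $i,i'$ exchanged. So this term is $-\alpha^{-1}f(\xi^{i,i',l})$.
\end{proof}

Two admissible families are
\begin{align}
 f_j(M)&=\prod_{i\in M}(x_j-X_i)^{-1},&&\Im x_j>0,\ s=0;\label{eq_rational}\\
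 f_j(M)&=\1_{\lambda_{k_j}<x_j}\prod_{i=1}^N|x_j-X_i|^s\prod_{i\in M}(x_j-X_i)^{-1},&&x_j\in\R,\ s>2.\label{eq_wall}
\end{align}
The second one is $C^1$ because the indicator jumps only where some $X_i=x_j$. In both cases $\nabla^l=-\partial/\partial x_l$, and $X_if_j(M)=x_jf_j(M)-f_j(M\setminus i)$ for $i\in M$. Hence \eqref{eq_master} closes:
\begin{multline}\label{eq_system}
 \alpha\sum_lh_l\frac{\partial I(\xi)}{\partial x_l}=\frac1L\sum_{(i,j)\in\xi}c_j^{S_i}\bigl[I(\xi-(i,j))-(x_j+2L^2)I(\xi)\bigr]\\
 +\sum_{(i,l)\notin\xi}r_l^{S_i}\Bigl[\alpha s\,I(\xi+(i,l))+\sum_{i'\in M_l}I(\xi^{i,i',l})\Bigr].
\end{multline}

\subsection{Distribution functions}
Assume $t_1<\dots<t_m$. The limit $s\to0$ of \eqref{eq_wall} leads to the following system, imposed for all $h\in\R^m$:
\begin{multline}\label{eq_system_zero}
 \alpha\sum_lh_l\frac{\partial F(\xi)}{\partial x_l}=\frac1L\sum_{(i,j)\in\xi}c_j^{S_i}\bigl[\1_{|M_j|\ge2}\,F(\xi-(i,j))-(x_j+2L^2)F(\xi)\bigr]\\
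 +\sum_{(i,l)\notin\xi}r_l^{S_i}\Bigl[\alpha\1_{M_l=\varnothing}\,F(\xi+(i,l))+\sum_{i'\in M_l}F(\xi^{i,i',l})\Bigr].
\end{multline}
On a line $x+u\1$ it reads $\d F/\d u=(B_x-u\Lambda)F$. By (a), the off-diagonal entries of $B_x$ are nonnegative. The matrix $\Lambda$ is diagonal, with entries $\Lambda(\xi)=(\alpha L)^{-1}\sum_{(i,j)\in\xi}c_j^{S_i}$. Let $\mathcal U_x(u,u')$ be the matrix that carries a solution from $u'$ to $u$. For $u>u'$ its entries are sums over paths of patterns with nonnegative weights. Let $*=[N]\times[m]$ be the full pattern.

\begin{theorem}\label{Theorem_finite}
For any $k_1,\dots,k_m\in[N]$, the system \eqref{eq_system_zero} has an entire solution with
$$
 F(\varnothing;x)=\P\bigl(\lambda_{k_j}(t_j)<x_j,\ j=1,\dots,m\bigr).
$$
If all $k_j=1$, then for each $x\in\R^m$ it is, up to a constant factor, the only solution with
\begin{equation}\label{eq_recessive}
 |F(x+u\1)|\le\exp\bigl(-\Lambda(*)u^2/2+O(|u|)\bigr),\qquad u\to-\infty.
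\end{equation}
Moreover,
\begin{equation}\label{eq_paths}
 \P\bigl(\lambda_1(t_j)<x_j,\ j=1,\dots,m\bigr)=\lim_{R'\to\infty}\lim_{R\to\infty}\frac{\mathcal U_x(0,-R)_{\varnothing,*}}{\mathcal U_x(R',-R)_{\varnothing,*}} .
\end{equation}
\end{theorem}
\begin{proof}
{\bf Step 1.} Let $I_s(\xi;x)$ be the expectation for the family \eqref{eq_wall}, viewed as a distribution in $x$. Let $s$ be bounded, with $\Re s>0$. For $M\ne\varnothing$, partial fractions bound the integral of $|f_j(M)|$ over a compact set of $x_j$ by
$$
 \frac C{\Re s}(1+|X|)^{C}\sum_{i\in M}\ \prod_{i'\in M\setminus i}|X_i-X_{i'}|^{-1}.
$$
By \eqref{eq_Mehler}, the joint density of the $X(t_j)$ is at most $C\prod_j\Delta(X(t_j))^\beta e^{-c|X(t_j)|^2}$. So the product of these bounds over $j$ is integrable. Thus $I_s$ is holomorphic in $\Re s>0$, and \eqref{eq_system} extends from $s>2$ to all $s>0$.

As $s\downarrow0$, the function $s|x-\lambda|^s/(x-\lambda)$ concentrates mass $1$ just to the right of $\lambda$ and mass $-1$ just to the left. After multiplication by $\1_{\lambda_k<x}$, these masses cancel at every eigenvalue except $\lambda_k$. Let $n(\xi)$ be the number of nonempty columns. By dominated convergence, $s^{n(\xi)}I_s(\xi)$ tends to
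\begin{equation}\label{eq_residue}
 F(\xi;x)=\E\prod_{j:M_j=\varnothing}\1_{\lambda_{k_j}(t_j)<x_j}\prod_{j:M_j\ne\varnothing}\Bigl[\delta\bigl(x_j-\lambda_{k_j}(t_j)\bigr)\operatorname*{Res}_{z=x_j}\prod_{i\in M_j}\frac1{z-X_i(t_j)}\Bigr].
\end{equation}
Multiplying \eqref{eq_system} by $s^{n(\xi)}$ and letting $s\downarrow0$ gives \eqref{eq_system_zero}. This system expresses every first derivative of $F$ as a polynomial matrix times $F$. So $F$ is smooth by elliptic regularity, and solving along rays from the origin shows that it is entire.

{\bf Step 2.} Let all $k_j=1$, so that \eqref{eq_wall} is nonnegative. The Dunkl Laplacian splits along the diagonal of $\R^N$ and its orthogonal complement. Hence the center of mass $\bar X(t)$ is independent of the relative positions. It is Gaussian, with mean $-2L^2$ and covariance $\alpha Le^{-|t-t'|/L}/N$. Shifting this Gaussian vector, with $c=c^{[m]}$ from (a), we get
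$$
 I_s(\xi;x+u\1)=\E\Bigl[f(\xi;x)\exp\Bigl(-\frac{uN}{\alpha L}\sum_jc_j(\bar X(t_j)+2L^2)-\Lambda(*)\frac{u^2}2\Bigr)\Bigr].
$$
Where $f\ne0$ we have $\bar X(t_j)\le x_j$. For $u<0$ we may therefore replace $\bar X(t_j)$ by $x_j$ to get an upper bound. Letting $s\downarrow0$ yields \eqref{eq_recessive}.

{\bf Step 3.} For $S\ne\varnothing$ we have $\sum_jc_j^S=1+\sum\tanh\frac d{2L}$, summed over the gaps $d$ between consecutive times of $S$. This increases strictly with $S$, so $\Lambda$ has its unique maximum at $*$.

We use Perron's theorem \cite[Chapter X, Theorem 11.2]{Ha}: if $z'=(\Lambda_0+o(1))z$ as $r\to\infty$, with $\Lambda_0$ real and diagonal, then for every nonzero solution $r^{-1}\log|z|$ tends to an eigenvalue of $\Lambda_0$, and $z/|z|$ approaches the corresponding eigenspace.

In the variable $r=u^2/2$, $u\to-\infty$, our equation is $F'=(-\Lambda+o(1))F$. So any nonzero solution obeying \eqref{eq_recessive} aligns with the coordinate $*$. Let $\ell_0$ be a row vector with $\ell_0F(u_0)\ne0$, and put $\ell(u)=\ell_0\,\mathcal U_x(u_0,u)$. Then $\ell'=\ell(\Lambda+o(1))$, and $\ell(u)F(u)$ is a nonzero constant. By \eqref{eq_recessive}, $\ell$ grows at the rate $\Lambda(*)$, so it also aligns with $*$. Therefore
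$$
 \ell_0F(u_0)=\lim_{R\to\infty}\bigl(\ell_0\,\mathcal U_x(u_0,-R)\bigr)_*\,F(*;x-R\1).
$$
Ratios of the left-hand sides are thus determined by $\mathcal U_x$ alone. This determines $F(x)$ up to a factor, and \eqref{eq_system_zero} then determines $F$ everywhere. Finally, take for $\ell_0$ the coordinate $\varnothing$, and $u_0=0$ or $R'$. Since $F(\varnothing;x+R'\1)\to1$, we obtain \eqref{eq_paths}.
\end{proof}

\section{A polymer independent of $\beta$: proof of Theorem \ref{Theorem_temperature}}

We use a third admissible family, with $s=0$. For $M\ne\varnothing$, let $f_j(M)$ be the divided difference of $z\mapsto e^{T_jz}$ at the points $X_i$, $i\in M$. Let $f_j(\varnothing)=1$, and set $T_j=0$ for empty columns. Then $\nabla^jf=T_jf$. The Leibniz rule for divided differences gives
$$
 X_if_j(M)=\frac{\partial f_j(M)}{\partial T_j}-\1_{|M|\ge2}\,f_j(M\setminus i),\qquad i\in M.
$$
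Take $h=\1$ and put $v_j(\xi)=L^{-1}\sum_{i\in M_j}c_j^{S_i}$. Proposition \ref{Proposition_master} becomes
\begin{multline}\label{eq_transport}
 \sum_jv_j(\xi)\Bigl(\frac\partial{\partial T_j}+2L^2\Bigr)I(\xi)=\alpha\Bigl(\sum_jT_j\Bigr)I(\xi)\\
 +\sum_{(i,j)\in\xi,\ |M_j|\ge2}\frac{c_j^{S_i}}L\,I(\xi-(i,j))+\sum_{(i,l)\notin\xi}\ \sum_{i'\in M_l}r_l^{S_i}\,I(\xi^{i,i',l}).
\end{multline}
At $T_j=0$, the factor $f_j(M)$ equals $1$ if $|M|\le1$ and $0$ otherwise.

Consider the following Markov process $(\xi(\tau),T(\tau))$. The coordinate $T_j$ decreases with speed $v_j(\xi)$. The pattern jumps to the patterns in the second line of \eqref{eq_transport}, at the rates written there, which are nonnegative by (a). Let $\kappa(\xi)$ be the total rate. When $T_j$ reaches $0$, column $j$ is erased if it has one mark, and otherwise the process is killed. Empty columns stay empty, and the speeds of nonempty columns are bounded below. So within a bounded time the process is either killed or reaches $\xi=\varnothing$, at a time $\tau_0$.

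By \eqref{eq_transport}, the product of $I(\xi(\tau);T(\tau))$ and $\exp\int_0^\tau(\kappa-2L^2\sum_jv_j+\alpha\sum_jT_j)$ is a bounded martingale. Since $I(\varnothing)=1$,
$$
 I(\xi;T)=\E_{\xi,T}\Bigl[\1_{\text{not killed}}\,\exp\Bigl(\int_0^{\tau_0}\bigl(\kappa-2L^2\textstyle\sum_jv_j\bigr)\d\tau\Bigr)\exp\Bigl(\alpha\displaystyle\int_0^{\tau_0}\textstyle\sum_jT_j\,\d\tau\Bigr)\Bigr].
$$
Only the last factor involves $\beta$. Summing over the patterns with one mark in each column gives
$$
 \mathcal M_N(\alpha):=\E\prod_j\sum_ie^{T_j\lambda_i(t_j)}=\int_0^\infty e^{\alpha a}\,Q_N(\d a),
$$
where $Q_N$ is a positive measure independent of $\beta$.

By Lemma \ref{Lemma_moments}, $\mathcal M_N(\alpha)$ converges for every $\alpha>0$. Hence the $Q_N$ are bounded and tight, and each $e^{\alpha a}$ is uniformly integrable for them. Any weak limit point $Q$ satisfies \eqref{eq_Laplace}.

It remains to find the mass. As $\beta\to\infty$, the variables $(\lambda_i+2L^2)/\sqrt L$ concentrate at the zeros of the $N$th Hermite polynomial. So the mass of $Q_N$ is $\prod_j\sum_ie^{T_j\lambda_i^\infty}$, where $\lambda_i^\infty$ are the rescaled zeros. They converge to $\mathfrak a_i$ by the Plancherel--Rotach asymptotics, cf.\ \cite[Section 6.1]{GK}. The sums converge too, since the sums with $T_j/2$ in place of $T_j$ are bounded in $N$. \qed

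\section{Edge limit: proof of Theorem \ref{Theorem_distributions}}

We first turn the finite system into one equation for a generating function, and then show that the generating functions are precompact.

\subsection{Generating functions}

\begin{proposition}\label{Proposition_limit}
Suppose that $I$ solves \eqref{eq_system} with $s=0$ in the direction \textup{(b)}. With $y_\varnothing=1$, set
\begin{equation}\label{eq_generating}
 G_N(x;y)=e^{-LY}\sum_\xi I(\xi;x)\prod_{i=1}^Ny_{S_i}.
\end{equation}
Then $\alpha\sum_le^{-t_l/L}\partial G_N/\partial x_l=\HH^N_xG_N$, where $\HH_x^N$ is a second order operator in $y$. Its coefficients are polynomials in $(x,y)$ of bounded degree, and they converge to those of $\HH_x$.
\end{proposition}
\begin{proof}
Keep $y_\varnothing$ as a variable for the moment, so that the sum over $\xi$ is homogeneous of degree $N$. In the last term of \eqref{eq_system}, let $A$ be row $i'$ and $B$ be row $i$. The coefficient vanishes unless $l$ is smaller than all elements of $B$, and then the new rows are $A_{\le l}\cup B$ and $A_{\ge l}$. Thus the right-hand side of \eqref{eq_system} acts on the sum by
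\begin{multline*}
 \sum_{S\ne\varnothing}y_S\Bigl[\frac{h_{S_-}}L\bigl(\partial_{S\setminus S_-}-(x_{S_-}+2L^2)\partial_S\bigr)+y_\varnothing\sum_{l\in S}h_l\,\partial_{S_{\le l}}\partial_{S_{\ge l}}\Bigr]\\
 +\sum_{A,B\ne\varnothing}\ \sum_{l\in A,\ l<B_-}r_l^B\,y_Ay_B\,\partial_{A_{\le l}\cup B}\,\partial_{A_{\ge l}} .
\end{multline*}
Now set $y_\varnothing=1$ and conjugate by $e^{-LY}$. This replaces $\partial_j$ by $\partial_j+L$ for the one-element sets. By homogeneity it replaces $\partial_\varnothing$ by $L^3-LY-\mathcal E$, where $\mathcal E=\sum_{S\ne\varnothing}y_S\partial_S$.

For $S=\{j\}$, the terms of orders $L^2$ and $L$ cancel, and the bracket becomes
$$
 h_j\bigl[\partial_j^2-x_j-Y-L^{-1}(\mathcal E+x_j\partial_j)\bigr].
$$
For $|S|\ge2$, the bracket becomes
$$
 L(h_{S_+}-h_{S_-})\partial_S+\1_{|S|=2}+\sum_{l\in S}\partial_{S_{\le l}}\partial_{S_{\ge l}}+O(L^{-1}),
$$
and $L(h_{S_+}-h_{S_-})\to-(t_{S_+}-t_{S_-})$. In the last sum $r_l^B=2(t_{B_-}-t_l)/L+O(L^{-2})$. A term survives only if $A_{\ge l}$ has one element, that is, $l=A_+$. Its limit is $2(t_{B_-}-t_{A_+})y_Ay_B\partial_{A\cup B}$. Together these limits give \eqref{eq_H}.
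\end{proof}

\subsection{Passage to the limit}
Let $I(\xi)$ equal \eqref{eq_residue} if all columns of $\xi$ are nonempty, and $0$ otherwise. By \eqref{eq_system_zero}, this vector solves \eqref{eq_system} with $s=0$. Its generating function \eqref{eq_generating} is the measure
$$
 J_N(\d x;y)=\E\Bigl[Z(y)\prod_j\1_{\lambda_{k_j}(t_j)\in\d x_j}\Bigr],\qquad Z(y)=\frac{e^{-LY}\prod_{i=1}^N\Psi_i}{\prod_jP_j'(x_j)},
$$
where $x_j=\lambda_{k_j}(t_j)$ inside $Z$, and $\Psi_i=\sum_{S\subset[m]}y_S\prod_{j\notin S}(x_j-X_i(t_j))$. Properties (1) and (3) hold for $J_N$. Further,
$$Z(y(z))=\prod_je^{-Lz_j}\frac{P_j(x_j+z_j)}{P_j'(x_j)}=\prod_j\bigl(z_j+O(z_j^2)\bigr),$$
so $\DD J_N$ is the joint law of the $\lambda_{k_j}(t_j)$.

The denominators in $Z$ are controlled by the next lemma, proved in the Appendix. Put
$$R=\prod_j\prod_{i\ne k_j}\max\bigl(1,|\lambda_{k_j}(t_j)-\lambda_i(t_j)|^{-1}\bigr).$$

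\begin{lemma}\label{Lemma_repulsion}
Let $p=1+\beta/2$ and $B\ge1$, and let $\Omega$ be the event that $|\lambda_{k_j}(t_j)|\le B$ for all $j$. Then $\E[R^p\1_\Omega]$ is bounded as $N\to\infty$.
\end{lemma}

We work on $\Omega$. Let $a_{ij}=(\ii-X_i(t_j))^{-1}$ and $\omega=\sum_j|w_j(\ii)|$. Then $|a_{ij}|\le1$ and $\sum_ia_{ij}=L+w_j(\ii)$. By \eqref{eq_Ward}, $\sum_{i,j}|a_{ij}|^2\le\omega$. We will use the inequality
\begin{equation}\label{eq_elementary}
 |1+b|\le\exp(\Re b+|b|^2/2),\qquad b\in\C.
\end{equation}

{\bf Step 1.} For $y$ in a bounded set,
$$
 \Psi_i\prod_ja_{ij}=1+\sum_j(y_j+x_j-\ii)a_{ij}+O\Bigl(\sum_j|a_{ij}|^2\Bigr).
$$
By \eqref{eq_elementary}, $|e^{-LY}\prod_i\Psi_i|\le e^{C\omega}\prod_je^{Lx_j}|P_j(\ii)|$. Next, put $b_{ij}=(x_j-\ii)a_{ij}$. Whenever $X_i(t_j)\ne x_j$,
$$
 \frac{|\ii-X_i(t_j)|}{|x_j-X_i(t_j)|}=\frac1{|1+b_{ij}|}\le\max\bigl(1,|x_j-X_i(t_j)|^{-1}\bigr)\exp\bigl(-\Re b_{ij}+C|a_{ij}|^2\bigr).
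$$
Indeed, at distance at least $1$ from $x_j$ the number $|1+b_{ij}|$ is bounded below, and at smaller distances $|a_{ij}|$ is bounded below. For the particle at $x_j$, the same exponential bounds $|\ii-x_j|$. Multiplying, we get
\begin{equation}\label{eq_denominator}
 \prod_j\frac{e^{Lx_j}|P_j(\ii)|}{|P_j'(x_j)|}\le Re^{C\omega}.
\end{equation}
Thus $|Z(y)|\le Re^{C\omega}$. By H\"older's inequality and Lemmas \ref{Lemma_local} and \ref{Lemma_repulsion}, the variation of $J_N$ on $[-B,B]^m$ is bounded, uniformly in large $N$ and bounded complex $y$.

By Cauchy's estimates, along a subsequence all Taylor coefficients of $J_N$ in $y$ converge vaguely, and they define an entire limit $J$. It solves \eqref{eq_main} by Proposition \ref{Proposition_limit}. It inherits (1) and (3), and $\DD J$ is the joint law of the $\A_{k_j}(t_j)$.

{\bf Step 2.} Let $y$ be as in (2), and put $\zeta_j=y_j+\ii(y_j+1)$. Then $|\Psi_i|\le\prod_j(|x_j-X_i(t_j)|+y_j)$. For real $d$ we have $|d|+y_j\le|d+\zeta_j|$ if $d\ge0$, and $|d|+y_j\le3|d+\zeta_j|$ in general. Only $k_j-1$ particles lie above $x_j$. With $\Pi_j(z)=e^{-Lz}P_j(z)/P_j(\ii)$, the bound \eqref{eq_denominator} therefore gives
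$$
 |Z(y)|\le CRe^{C\omega}\prod_j|\Pi_j(x_j+\zeta_j)|\le CRe^{C\omega}\prod_j|\Pi_j(\zeta_j)|\,e^{C|w_j(\zeta_j)|}.
$$
The second inequality uses \eqref{eq_elementary} and \eqref{eq_Ward}.

We have $\log|\Pi_j(\zeta_j)|=\Re\int_\ii^{\zeta_j}w_j(z)\,\d z$, and Lemma \ref{Lemma_local} applies on the segment of integration. So this integral equals $-\frac23\Re(\zeta_j^{3/2}-\ii^{3/2})$ plus a random variable of sub-Gaussian norm $O(\log(2+y_j))$. Similarly, $|w_j(\zeta_j)|\le|\zeta_j|^{1/2}$ up to a variable of bounded sub-Gaussian norm. As $y_j\to\infty$ we have $\arg\zeta_j\to\pi/4$, so $\Re\zeta_j^{3/2}\ge cy_j^{3/2}-C$. H\"older's inequality now gives (2) for $J_N$, for each fixed $y$ and all large $N$, with constants independent of $y$. The bound passes to $J$. \qed

\section{Uniqueness: proof of Theorem \ref{Theorem_uniqueness}}

\subsection{Construction of the solution}
For the family \eqref{eq_rational}, with $g_{ij}=(x_j-X_i(t_j))^{-1}$, the generating function is
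$$
 G_N(x;y)=e^{-LY}\,\E\prod_{i=1}^N\Bigl(1+\sum_{S\ne\varnothing}y_S\prod_{j\in S}g_{ij}\Bigr).
$$
If the numbers $\|y\|/\Im x_j$ are bounded, the $i$th factor is $1+\sum_jy_jg_{ij}+O(\|y\|^2\sum_j|g_{ij}|^2)$. By \eqref{eq_elementary} and \eqref{eq_Ward},
\begin{equation}\label{eq_G_bound}
 |G_N(x;y)|\le\E\exp\sum_j\Bigl(\Re\bigl(y_jw_j(x_j)\bigr)+C\|y\|^2\frac{|w_j(x_j)|}{\Im x_j}\Bigr).
\end{equation}
On compact subsets of the upper half-plane, $|w_j(x_j)|\le C|w_j(\ii)|$ by \eqref{eq_Ward}. So the $G_N$ are locally bounded. By Montel's theorem and Proposition \ref{Proposition_limit}, a subsequence converges to a solution $G$ of \eqref{eq_main} with $G(x;0)=1$. Since $\DD G_N=\E\prod_jw_j(x_j)$, Lemma \ref{Lemma_moments} gives \eqref{eq_resolvents}.

Fix $x$ and let $u\in\Gamma$ be large. Then $\Im(x_j+u)\ge c|u|$, and Lemma \ref{Lemma_local} gives
$$w_j(x_j+u)=-\sqrt u+O(|u|^{-1/2})+\chi_j/|u|,$$
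where $\chi_j$ has bounded sub-Gaussian norm. Insert this into \eqref{eq_G_bound}, and use $\|y\|\le|u|$ and $\|y\|\le1+\|y\|^2$. This proves \eqref{eq_class}.

\subsection{Two solutions coincide}
The plan is to show that the difference of two solutions decays too fast in too wide a sector. Let $G,\tilde G$ be two solutions, fix $x$, and put $H(u;y)=e^{\sqrt u\,Y}(G-\tilde G)(x+u\1;y)$. The conjugation replaces $\partial_j$ by $\partial_j-\sqrt u$, and \eqref{eq_main} turns into
$$
 2\sqrt u\;\mathcal EH=\Bigl(\HH_x+\frac{\alpha Y}{2\sqrt u}-\alpha\frac\partial{\partial u}\Bigr)H,\qquad\mathcal E=\sum_Sy_S\partial_S .
$$
Give $y_S$ the degree $|S|$. Let $H_d$ be the part of $H$ of degree $d$, and let $|H_d|$ be the sum of the absolute values of its coefficients. Then $H_d=0$ for $d\le0$.

The operator $\mathcal E$ multiplies a monomial of degree $d$ by at least $d/m$. In \eqref{eq_H}, the second order terms lower the degree by one, the first order terms preserve it, and the others raise it by one or two. Hence, for $d\ge1$ and $|u|\ge1$,
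\begin{equation}\label{eq_recursion}
 d\,|u|^{1/2}|H_d|\le C\bigl(d^2|H_{d+1}|+d|H_d|+|H_{d-1}|+|H_{d-2}|+|\partial_uH_d|\bigr).
\end{equation}

Take $u_0$ with $0.3\pi\le\arg u_0\le0.98\pi$ and large $\rho=|u_0|$. The disk $|u-u_0|\le\rho/100$ lies in $\Gamma$. For a constant $K\ge1$, define on this disk
$$
 b_d(u)=|H_d(u)|\,\sqrt{d!}\,\bigl(\sqrt\rho/K\bigr)^{d/2}.
$$
For $1\le d\le\rho^{3/2}/4$, apply Cauchy's estimate on the polydisk $\|y\|\le d^{1/2}\rho^{1/4}$, using \eqref{eq_class}. There are at most $C^d$ monomials of degree $d$, so $|H_d|\le C^d(d\sqrt\rho)^{-d/2}$. Thus $b_d\le1$ in this range if $K$ is large.

Next, bound $\partial_uH_d$ in \eqref{eq_recursion} by Cauchy's estimate on a circle of radius $K/\sqrt\rho$. With $C$ independent of $K$, we obtain
$$
 b_d(u)\le C\Bigl(\frac{\sqrt{Kd}}{\rho^{3/4}}+\frac1{\rho^{1/4}}+\frac1K\Bigr)\max\Bigl\{b_{d'}(u'):\ d'\le d+1,\ |u'-u|\le\frac K{\sqrt\rho}\Bigr\}.
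$$
Choose $K$ large, and then $\eps\le1/(100K)$ small. For large $\rho$ and $d\le2\eps\rho^{3/2}$, the prefactor is at most $\frac12$. Starting from $u_0$ and a fixed $d$, we can iterate $\lfloor\eps\rho^{3/2}\rfloor$ times without leaving the disk or this range of degrees. Therefore $b_d(u_0)\le2^{-\lfloor\eps\rho^{3/2}\rfloor}$.

So each Taylor coefficient of $H$ is $O(\exp(-c|u|^{3/2}))$ in a sector of opening $0.68\pi>2\pi/3$. Mapping a translate of this sector onto a half-plane gives a bounded holomorphic function that decays faster than any exponential. It vanishes by the Phragm\'en--Lindel\"of theorem. Hence $G=\tilde G$.

\subsection{Recovering the law}
Let $\nu$ be the finite measure on $\R^m$ defined by
$$\int\prod_j\varphi_j(\lambda_j)\,\d\nu=\E\prod_j\sum_i\frac{\varphi_j(\A_i(t_j))}{(\ii-\A_i(t_j))^{2}} .$$
Differentiate and integrate \eqref{eq_resolvents} in the $x_j$. By partial fractions, this gives the above integral for all bounded rational $\varphi_j$ with poles in the upper half-plane.

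For $k>0$, the function $e^{-\ii k\lambda}$ is the bounded pointwise limit of $(1+\ii k\lambda/n)^{-n}$, which has this form. So \eqref{eq_resolvents} determines $\int e^{T\cdot\lambda}\,\d\nu$ when all $T_j\in-\ii\R_{>0}$. This integral is holomorphic for $\Re T_j>0$ and continuous up to the boundary. By boundary uniqueness, applied one variable at a time, it is determined for all $T_j>0$. Applying $\prod_j(\ii-\partial/\partial T_j)^2$ yields the moments \eqref{eq_Laplace}. They determine the law of $\A$ by \cite[Theorem 1.4]{GXZ}. \qed

\section{Appendix: repulsion at several times}

\begin{proof}[Proof of Lemma \ref{Lemma_repulsion}]
Let $W=[-B-2,B+2]$. For each $j$, condition on the set $A_j$ of labels lying in $W$ at time $t_j$, and on the positions of all other labels. Put
$$
 n=1+\sum_j\Bigl(|A_j|+\sum_{i\notin A_j}\frac1{1+X_i(t_j)^2}\Bigr).
$$
Then $n\le C(1+\omega)$, so $n$ has uniformly sub-Gaussian tails by Lemma \ref{Lemma_local}. It suffices to bound the conditional expectation of $R^p\1_\Omega$ by $\exp(Cn^{3/2})$.

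There are at most $n^m$ ways to choose labels $i_j\in A_j$. Fix one choice, and condition also on the positions $X_{i_j}(t_j)\in[-B,B]$. For $i\in A_j\setminus\{i_j\}$ put $\phi_{ij}=\max(1,|X_i(t_j)-X_{i_j}(t_j)|^{-p})$. We claim that, given in addition all coordinates other than $X_i(t_j)$,
\begin{equation}\label{eq_one_particle}
 \E\,\phi_{ij}\le\exp(C\sqrt n).
\end{equation}
Integrating the at most $n$ factors $\phi_{ij}$ one after another, and summing over the choices of labels, then finishes the proof.

To prove \eqref{eq_one_particle}, let $a=X_{i_j}(t_j)$. By \eqref{eq_Mehler}, the conditional density of $X_i(t_j)$ on $W$ is $f(\lambda)=|\lambda-a|^\beta e^{V(\lambda)}$, where
$$
 V(\lambda)=\beta\sum_{i'\ne i,i_j}\log|\lambda-X_{i'}(t_j)|-\gamma\lambda^2+(\text{a convex function}).
$$
The coefficient $\gamma$ is bounded in $N$, because the times are distinct and $v(1-e^{-2t/L})\to2\alpha t$.

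Put $\ell=\sqrt n$. Let $\langle\cdot\rangle$ denote the average over $e^{-\ell}\le|r|\le1$ with density $1/(2\ell|r|)$, which is at most $e^\ell$. For every real $d\ne0$,
$$\int_{e^{-\ell}}^1\log\Bigl|1-\frac{r^2}{d^2}\Bigr|\,\frac{\d r}r\ge-C\min(1,d^{-2}).$$
This follows from scale invariance for $|d|\le2$, and from Taylor's formula otherwise. Hence, for $|\lambda-a|\le1$,
$$
 \langle V(\lambda+r)\rangle\ge V(\lambda)-C-Cn/\ell .
$$
The bound on the density gives $\langle\log|\lambda+r-a|\rangle\ge-\ell-2$ and $\langle f(\lambda+r)\rangle\le e^\ell$. By Jensen's inequality, $\langle\log f(\lambda+r)\rangle\le\ell$. Combining these estimates, $V(\lambda)\le C\sqrt n$ for $|\lambda-a|\le1$. Therefore
$$
 \E\,\phi_{ij}\le1+e^{C\sqrt n}\int_{-1}^1|r|^{\beta-p}\,\d r .
$$
The integral is finite since $\beta-p>-1$, and \eqref{eq_one_particle} follows.
\end{proof}

\end{document}
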